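\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\Diff{{\rm Diff}}
\def\vol{{\rm vol}}
\def\spec{{\rm spec}}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\bP{{\mathbf P}}
\def\bE{{\mathbf E}}
\def\RRR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cS{{\mathcal S}}
\def\eps{\varepsilon}
\def\vfi{\varphi}
\def\step#1{\medskip\noindent$\bullet$ {\it #1 step:}}

\begin{document}

\title{Finiteness and absolute continuity of stationary measures for typical random walks on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed manifold and consider the random walk on $M$ driven by $m\geq 2$ diffeomorphisms, which are not assumed to be hyperbolic, contracting or volume preserving. We show that, after an arbitrarily small typical perturbation of these diffeomorphisms, there are only finitely many ergodic stationary measures, and that the walk equidistributes towards one of them from every starting point. This is the analogue of Palis' finiteness conjecture for random compositions of finitely many maps. We also show that each of these measures is absolutely continuous if the entropy of the step distribution exceeds the rate of volume contraction, and singular if it is smaller. As a consequence, an open and dense set of pairs of diffeomorphisms acts on $L^2(M)$ with a spectral gap.
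\end{abstract}

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $d\geq 1$, with normalized volume $\vol$. Fix $m\geq 2$ and a probability vector $p=(p_1,\dots,p_m)$ with positive entries. A tuple $(F_1,\dots,F_m)$ of diffeomorphisms of $M$ defines a random walk $x_{k+1}=F_{a_{k+1}}x_k$, where the \emph{letters} $a_1,a_2,\dots$ are independent with law $p$. Its Markov operator acts on functions and on measures by
$$
P\vfi=\sum_a p_a\,\vfi\circ F_a,\qquad \sigma P=\sum_a p_a\,F_a\sigma .
$$
A probability measure $\nu$ is \emph{stationary} if $\nu P=\nu$.

Bekka and Guivarc'h \cite{BG} showed that averaging operators can have a spectral gap even when the step distribution is singular, provided a non-amenability condition holds. For an action on $M$, their result concerns the unitary representation on $L^2(M)$. It leaves open whether the condition is typically satisfied, and it does not describe the operator $P$, which governs the walk itself. If the transition probabilities had densities, smoothing would give finitely many stationary measures (see \cite{Ar}). Here they are supported on $m$ points.

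Our main result is that the conclusion holds nevertheless, for typical tuples.

\begin{theorem}\label{Theo1}
Let $\mathcal V$ be a neighbourhood of the identity in $\Diff^\infty(M)$. There exists a probability measure $\PP$ on $\mathcal V^m$ such that, for every $(f_1,\dots,f_m)\in\Diff^2(M)^m$ and $\PP$-almost every $(\phi_1,\dots,\phi_m)$, the walk defined by $F_a=f_a\circ\phi_a$ has the following properties.
\begin{itemize}
\item[(i)] There are only finitely many ergodic stationary measures $\nu_1,\dots,\nu_s$. Their supports are pairwise disjoint, and are the minimal sets of the semigroup generated by the $F_a$.
\item[(ii)] There are continuous functions $u_i\geq 0$ with $u_1+\dots+u_s=1$ such that, for \emph{every} starting point $x_0$, the measures $\frac1n\sum_{k<n}\delta_{x_k}$ converge to $\nu_i$ with probability $u_i(x_0)$.
\item[(iii)] For some integer $q\geq1$, the operators $P^{qn}$ converge strongly on $C(M)$ to a projection of finite rank.
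\end{itemize}
\end{theorem}

The second result decides whether the measures $\nu_i$ have densities. Let $JF$ denote the Jacobian of $F$ with respect to $\vol$, and set $H(p)=-\sum_a p_a\log p_a$. For a stationary measure $\nu$, set
$$
\chi(\nu)=\sum_a p_a\int\log JF_a\,d\nu,\qquad
h(\nu)=\sum_a p_a\int\log\frac{dF_a\nu}{d\nu}\,dF_a\nu .
$$
Thus $\chi(\nu)$ is the sum of the Lyapunov exponents and $h(\nu)$ is the Furstenberg entropy.

\begin{theorem}\label{Theo2}
In the situation of Theorem~\ref{Theo1}, almost surely every ergodic stationary measure $\nu$ satisfies
$$
h(\nu)=\min\{H(p),-\chi(\nu)\}.
$$
It is absolutely continuous if $H(p)+\chi(\nu)>0$, and singular if $H(p)+\chi(\nu)<0$.
\end{theorem}

In particular, for every $1\leq r\leq\infty$, the conclusions of both theorems hold on a dense subset of $\Diff^r(M)^m$.

\begin{remark}
(i) Palis \cite{Pa} conjectured that every diffeomorphism can be approximated by one with finitely many attractors, carrying physical measures whose basins cover almost all of $M$. Theorem~\ref{Theo1} proves the corresponding statement as soon as a second generator is allowed.

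(ii) Neither theorem holds for all tuples. For Theorem~\ref{Theo1}, take every $F_a$ equal to the identity. For Theorem~\ref{Theo2}, take the singular Bernoulli convolutions of Erd\H os \cite{Er}, with the two contractions extended to diffeomorphisms of the circle.

(iii) For finitely supported walks, finiteness was known under structural hypotheses: on the circle in the absence of an invariant measure \cite{Ma}, for mostly contracting walks \cite{BM}, and for conservative or nearly conservative walks with expansion properties \cite{BRH,DD,BZ}. In the conservative case, expansion is dense if the number of generators is allowed to grow \cite{Po,ES}. We know of no earlier finiteness theorem for a dense set of tuples of fixed size in dimension $d\geq2$.

(iv) The threshold in Theorem~\ref{Theo2} is the one found by Solomyak \cite{So} for Bernoulli convolutions, and in \cite{SSU} for families of interval maps satisfying a transversality condition. For absolute continuity under expansion hypotheses, see \cite{BLOR,BZ}.

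(v) We do not prove that the conclusions hold on an open set, nor that the convergence in Theorem~\ref{Theo1}(iii) is exponential. The generators are perturbed independently, so the two theorems do not cover symmetric walks. The proof needs infinitely many parameters, and does not settle the spectral gap problem for dense subgroups of compact Lie groups.
\end{remark}

We give two consequences. The first is immediate from Theorem~\ref{Theo2}.

\begin{corollary}
Assume that $\sum_a p_a\log Jf_a>-H(p)$ everywhere on $M$, as is the case when the $f_a$ preserve volume. If $\mathcal V$ is small enough, then almost surely every stationary measure of the perturbed walk is absolutely continuous.
\end{corollary}

For the second, observe that a tuple $(F_a)$ defines an action of the free group ${\mathbb F}_m$ on $M$, and hence a unitary representation
$$
\lambda_M(g)\psi=\sqrt{J(g^{-1})}\;\psi\circ g^{-1},\qquad \psi\in L^2(M).
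$$
A probability measure $\mu$ on ${\mathbb F}_m$ is \emph{adapted} if its support generates ${\mathbb F}_m$.

\begin{corollary}\label{Cor}
Let $1\leq r\leq\infty$. The tuples with no common invariant probability measure form an open and dense subset of $\Diff^r(M)^m$. For each of them, $r_\spec(\lambda_M(\mu))<1$ for every adapted probability measure $\mu$ on ${\mathbb F}_m$.
\end{corollary}

The proofs rest on the following observation. The position of the walk at a late time, read at a given resolution, has bounded entropy. It therefore hardly depends on a typical earlier letter (compare \cite{KV}). If the generators contain independent small bumps, a concentration argument shows that it hardly depends on a small \emph{continuous} displacement at that step either. So the walk behaves as if its transition probabilities had densities, up to an error which is summable over a sequence of scales. The result is a form of the asymptotic strong Feller property of Hairer and Mattingly \cite{HM}. The use of random perturbations at all scales goes back to the work of Kaloshin and Hunt \cite{KH} and of Tsujii \cite{Ts}. The proof of Theorem~\ref{Theo2} is in the spirit of the transversality method \cite{So,PS}.

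We construct $\PP$ in Section~\ref{Sec2} and show in Section~\ref{Sec3} that trajectories rarely meet. Theorem~\ref{Theo1} is proved in Section~\ref{Sec4}, Theorem~\ref{Theo2} in Section~\ref{Sec5}, and Corollary~\ref{Cor} in Section~\ref{Sec6}.

\section{Construction of the measure $\PP$}\label{Sec2}

The letters $C$ and $c$ denote positive constants depending only on $M$, $p$ and the $f_a$. ``Almost surely'' refers to the perturbation. The symbols $\bP$ and $\bE$ refer to the letters $a_1,a_2,\dots$, the perturbation being fixed.

For an integer $L\geq L_0$, called a \emph{level}, set
$$
\ell=\log_2L,\qquad \rho=e^{-L},\qquad \eta=e^{-L\ell}.
$$
Choose a maximal $\rho$-separated subset of $M$ and call its points the \emph{sites} of level $L$. Let $v(x)$ be a site nearest to $x$, chosen measurably, and set $Q_v=\{x: v(x)=v\}$.

Fix a finite atlas of volume preserving charts. Near a site $v$ we use one of these charts, which contains a ball of fixed radius about $v$, translated so that $v=0$. Fix $\beta\in C_c^\infty(\RRR^d)$ equal to $1$ on a ball so large that $\beta(y/\rho)=1$ on $B(v,3\rho)$. For $\xi=(\xi',\xi'')\in[-\eta,\eta]^d\times[-\eta,\eta]$, set
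$$
\phi_{v,\xi}(y)=y+\beta(y/\rho)(\xi'+\xi''y).
$$
Let $\xi_{a,v}$ be independent variables, uniform in the corresponding cubes, one for each letter, each level and each site of that level.

Divide the sites of level $L$ into boundedly many classes, so that the supports are disjoint within each class. Let $\phi_{a,L}$ be the composition of the maps $\phi_{v,\xi_{a,v}}$, class after class. Its $C^k$ distance to the identity is at most $C_k\eta\rho^{-k}$, which is summable in $L$ for each $k$. Hence
$$
\phi_a=\phi_{a,L_0}\circ\phi_{a,L_0+1}\circ\cdots
$$
converges in $\Diff^\infty(M)$, and lies in $\mathcal V$ if $L_0$ is large. We let $\PP$ be the law of $(\phi_1,\dots,\phi_m)$.

For Corollary~\ref{Cor} we need to keep track of Jacobians. Set $N=M\times\RRR/\ZZ$ and lift a diffeomorphism $F$ to $N$ by
$$
F(x,\tau)=(Fx,\ \tau+\log JF(x)).
$$
We write $z_k$ for the walk on $N$ and $x_k$ for its projection to $M$. The site of a point of $N$ is that of its projection. The maps $F_a^{\pm1}$ are $\Lambda$-Lipschitz on $M$ and on $N$, for a constant $\Lambda\geq2$.

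Given a level $L$, let $\overline F_a(z,\cdot)$ be the law of $F_az$ when the variables of level $L$ are replaced by independent copies, the other variables being kept. We use the same notation on $M$.

\begin{lemma}\label{Lem1}
Fix a level $L$. For a site $v$, let $V(v)$ be the set of sites within distance $C\rho$ of $v$, with $C$ large enough.
\begin{itemize}
\item[(i)] The germ of $F_a$ at $x$ depends on the variables of level $L$ only through the $\xi_{a,v'}$ with $v'\in V(v(x))$.
\item[(ii)] Given all variables other than $\xi_{a,v(x)}$, the point $F_ax$ falls in a given ball of radius $\kappa$ with probability at most $(C\kappa/\eta)^d$.
\item[(iii)] $\Vert\overline F_a(z,\cdot)-\overline F_a(z',\cdot)\Vert_{TV}\leq C\,d(z,z')/\eta$ for $z,z'\in N$.
\item[(iv)] For $x\in M$, the density of $\overline F_a(x,\cdot)$ has a gradient of total mass at most $C/\eta$.
\end{itemize}
\end{lemma}

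\begin{proof}
The factors of level at least $L$ are applied first, and together they move a point by at most $C\eta$, which is much smaller than $\rho$. This gives (i).

Let $v=v(x)$ and condition on all variables other than $\xi=\xi_{a,v}$. Then $F_a=\alpha_2\circ\phi_{v,\xi}\circ\alpha_1$, where $\alpha_1^{\pm1}$ and $\alpha_2^{\pm1}$ are uniformly bounded in $C^2$, and $\alpha_1$ maps $B(x,\eta)$ into $B(v,2\rho)$. Over this ball, $\phi_{v,\xi}$ acts by
$$
(y,\tau)\mapsto\big((1+\xi'')y+\xi',\ \tau+d\log(1+\xi'')\big).
$$
Given $\xi''$, the first coordinate is uniform in a cube of side $2\eta$. This gives (ii) and (iv). Moving $(y,\tau)$ by $\kappa\leq\eta$ amounts to a change of the variable $\xi$ which displaces it by $O(\kappa)$ and has Jacobian $1+O(\kappa)$. This gives (iii) for $d(z,z')\leq\eta$, and (iii) is trivial otherwise.
\end{proof}

\section{Separation of trajectories}\label{Sec3}

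Set $K=\lfloor\ell^{1/3}\rfloor$, $K_1=K\lceil\ell^5\rceil$ and $n=\lceil 2^{3\ell^4}\rceil$. An index $k\leq n$ is \emph{repeated} if $d(x_k,x_l)\leq\rho^{1/2}$ for some $l\leq n$ with $l\neq k$.

\begin{proposition}\label{PropSep}
Almost surely, for all large $L$, the following holds for every starting point $x_0$.
\begin{itemize}
\item[(i)] For all $k\geq K_1$ and $y\in M$, we have $\bP(d(x_k,y)\leq\rho^{1/2})\leq e^{-c\ell^5}$.
\item[(ii)] For $K\leq T\leq n$, the expected number of repeated indices $k\leq T$ is at most $CT\ell^{-1/3}\log\ell$.
\end{itemize}
\end{proposition}

The proof has four steps. Each assertion holds almost surely for all large $L$.

\step{First} Let $\kappa=e^{-L\ell^3}$. If $X\subset M$ is $\rho^{1/2}$-separated and $|X|\leq\ell$, then at most $|X|$ pairs $(a,x)$ with $x\in X$ satisfy $d(F_ax,X)\leq\kappa$.

Suppose that $|X|=k$ and that there are $k+1$ such pairs. Move the points of $X$ to a fixed $\kappa$-net. We obtain $k+1$ conditions of the form $d(F_ax,x')\leq C\kappa$. By Lemma~\ref{Lem1}(i), they are independent given the other levels. By Lemma~\ref{Lem1}(ii), the probability that such a configuration exists is at most
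$$
\sum_{k\leq\ell}(C\kappa^{-d})^k(mk^2)^{k+1}(C\kappa/\eta)^{d(k+1)}\leq\kappa^d e^{CL\ell^2}.
$$
This is summable in $L$, and the Borel--Cantelli lemma applies.

\step{Second} Let $r=e^{-\sqrt L}$ and $p_*=\max_a p_a$. For all $x_0$ and $y$, we have
\begin{gather}
\bP(d(x_k,y)\leq r)\leq 2p_*^K\qquad(k\geq K),\label{short1}\\
\bE\,\#\{k\leq2K:\ d(x_k,x_l)\leq r\text{ for some }l\leq 2K,\ l\neq k\}\leq C\log K.\label{short2}
\end{gather}

Consider a set of at most $3K+1$ words, closed under taking prefixes, and the images of $x_0$ under these words. The integers $L(i)=\lceil L^{1/4}\rceil\lceil\ell\rceil^{4i}$, for $0\leq i\leq(3K+1)^2$, are at most $L^{1/3}$. The intervals
$$
\big(e^{-2L(i)\ell^3},\ e^{-L(i)/2}\big]
$$
are disjoint, so one of them contains no distance between two of our points. For this $i$, the relation $d(x,x')\leq e^{-2L(i)\ell^3}$ is an equivalence relation on these points, and it identifies any two at distance at most $2r$.

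Form the directed graph whose vertices are the classes, with one edge labelled $a$ from the class of $x$ to that of $F_ax$ whenever our words contain this step. By the gap, an edge is determined by its origin and its label. Apply the first step at level $L(i)$ to a set of representatives. It shows that this connected graph has no more edges than vertices. So it has at most one cycle.

In such a graph, there are at most two directed paths of given length between two given vertices. Indeed, the lifts of the endpoint to the universal cover form an orbit of a cyclic group acting freely on a tree, and at most two points of such an orbit are equally far from a given vertex. Hence at most two words of length $K$ send $x_0$ into a given ball of radius $r$. With the Markov property, this gives \eqref{short1}.

Now consider a single word of length $2K$. If its path revisits a vertex, then it closes a cycle, follows this cycle for some number $s$ of further steps, and afterwards meets only new vertices. So at most $2(s+1)$ indices are counted in \eqref{short2}, and the word has two equal subwords of length $s$ at different positions. The latter event has probability at most $(2K)^2p_*^s$. This gives \eqref{short2}.

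\step{Third} Consider a word of length $K_1$ and a set $X\subset M$. Call $k<K_1$ \emph{private relative to $X$} if $x_k$ is at distance more than $r$ from $X$ and from every $x_l$ with $l<K_1$, $l\neq k$. We claim that, if $|X|\leq2K_1$, then
\begin{equation}\label{private}
\bP(\text{no index is private relative to }X)\leq e^{-c\ell^5}.
\end{equation}

Call $k$ \emph{old} if $x_k$ is within distance $r$ of $X$ or of an earlier point, and \emph{new} otherwise. The points with new indices are $r$-separated, so a ball of radius $r$ contains boundedly many of them. A new index which is not private is close to a later index, which is old. Hence, if no index is private, at least $cK_1$ indices are old.

Let $O_t$ be the number of old indices in $[tK,(t+1)K)$. For $t\geq1$, by \eqref{short1} and \eqref{short2},
$$
\bE\big(O_t/K\mid a_1,\dots,a_{(t-1)K}\big)\leq CK^{-1}\log K+6K_1p_*^K=o(1).
$$
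Moreover, $O_t/K\leq1$, and $O_t$ is determined by the first $(t+1)K$ letters. Summing over the $t$ of a given parity, we obtain $\bE\exp(\sum_t O_t/K)\leq e^{o(\ell^5)}$. Markov's inequality gives \eqref{private}.

\step{Fourth} We prove (i) and (ii). It suffices to prove (i) for $k=K_1$. Suppose that it fails, with the constant $c$ of \eqref{private}. We can then choose successively three words $w_1,w_2,w_3$ which send $x_0$ into $B(y,\rho^{1/2})$, such that $w_i$ has an index $k_i$ which is private relative to the points visited before time $K_1$ by the $w_{i'}$ with $i'<i$. We show that the existence of such a configuration has summable probability.

Move $x_0$ and $y$ to a fixed $\rho^{1/2}$-net. As $\Lambda^{K_1}=e^{o(L)}$, the trajectories move by at most $e^{-L/2+o(L)}$. We use the variables of level $L'=\lceil L^{3/4}\rceil$. At this level the spacing of the sites is much smaller than $r$, and the amplitude is $e^{-o(L)}$. Fix $x_0$, $y$, the words, the indices $k_i$, and the sites $v_i$ of the three private points. There are $e^{dL+o(L)}$ choices. Let $\xi_i$ be the variable attached to $v_i$ and to the letter of $w_i$ in position $k_i+1$. These three variables are distinct.

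Say that a step \emph{uses} a variable if Lemma~\ref{Lem1}(i) allows it to depend on that variable. Our configuration implies the following events $E_i$: the trajectory of $w_i$ has site $v_i$ at time $k_i$, uses $\xi_i$ at no other step, does not use $\xi_{i'}$ for $i'>i$, and ends within $e^{-L/2+o(L)}$ of $y$.

The event $E_i$ does not depend on $\xi_{i'}$ for $i'>i$. On $E_i$, all steps other than the private one may be computed with $\xi_i=0$. So, given the other variables, $E_i$ forces the private step to send a fixed point of $Q_{v_i}$ into a fixed ball of radius $e^{-L/2+o(L)}$. Integrate over $\xi_3$, $\xi_2$, $\xi_1$ in this order. By Lemma~\ref{Lem1}(ii), the event $E_1\cap E_2\cap E_3$ has probability at most $e^{-3dL/2+o(L)}$. The total probability is thus at most $e^{-dL/2+o(L)}$, which proves (i).

For (ii), use \eqref{short2} in windows of length $2K$ when $|k-l|\leq K$, use \eqref{short1} when $K<|k-l|<K_1$, and use (i) otherwise. The expected proportion of repeated indices is at most
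$$
C\big(K^{-1}\log K+K_1p_*^K+ne^{-c\ell^5}\big).
$$
This proves (ii). \qed

\section{Proof of Theorem~\ref{Theo1}}\label{Sec4}

From now on, we use the sequences
$$
\ell_j=2^{2^j},\qquad L_j=2^{\ell_j},\qquad \delta_j=e^{-L_j^2},\qquad T_j=L_{j+1}^3,\qquad \eps_j=\ell_j^{-1/4}.
$$
When $j$ is fixed, we work at level $L=L_j$ and write $T=T_j$. Then $n=T_{j+1}$. By Proposition~\ref{PropSep}, the probabilities in (i) are at most $n^{-11}$, and the expected proportion of repeated indices $k\leq2T$ is $o(\eps_j)$, uniformly in the starting point.

For a signed measure $\sigma$ on $N$ or on $M$, set
$$
\Vert\sigma\Vert_j=\sup\{|\sigma(\vfi)|:\ 0\leq\vfi\leq1,\ {\rm Lip}(\vfi)\leq1/\delta_j\}.
$$
The essential tool is the following proposition, in which $\overline P=\sum_a p_a\overline F_a$.

\begin{proposition}\label{PropMain}
Almost surely, for all large $j$, all $z\in N$ and all $t$ with $T_j\leq t\leq T_{j+1}$, we have
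$$
\Big\Vert\delta_zP^t-\frac1{T_j}\sum_{k<T_j}\delta_zP^k\,\overline P\,P^{t-k-1}\Big\Vert_{j+1}\leq\eps_j .
$$
\end{proposition}

We need a concentration lemma, which will be used again in Section~\ref{Sec5}. Fix $j$ and a letter $a$. Let $\cS$ be a random set of sites, containing each site independently with probability $n^{-2}$. Write $\EE_v$ for the expectation over $\cS$ conditional on $v\in\cS$. Let $\omega_\cS$ be the family of all variables, of all levels, except the $\xi_{a,v'}$ with $v'\in V(v)$ for some $v\in\cS$.

A site $v\in\cS$ \emph{blocks} a step of the walk if this step has letter $a$ and starts from a point $x$ with $V(v(x))\cap V(v)\neq\emptyset$. This implies $d(x,v)\leq C\rho$. Let $P_\cS$ be the kernel of the walk killed at its first blocked step. By Lemma~\ref{Lem1}(i), it depends only on $\omega_\cS$. A union bound gives:
\begin{itemize}
\item[$(*)$] conditional on $v\in\cS$, a given trajectory of length at most $n$ is blocked by a site other than $v$ with probability at most $C/n$.
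\end{itemize}

\begin{lemma}\label{Lem2}
For each $j$, let at most $e^{n^3}$ families $(X_v,w_v)$ be given, indexed by $\cS$ and $v\in\cS$. Assume that $w_v$ is a function of $\omega_\cS$, that $X_v$ is a function of $\omega_\cS$ and of $(\xi_{a,v'})_{v'\in V(v)}$, and that
$$
0\leq X_v\leq w_v,\qquad \sum_{v\in\cS}w_v\leq1 .
$$
Let $\overline X_v$ be the conditional expectation of $X_v$ given $\omega_\cS$. Almost surely, for all large $j$, each of these families for which $w_v\leq n^{-10}$ for all $\cS$ and $v$ satisfies
$$
\Big|\sum_v\EE_vX_v-\sum_v\EE_v\overline X_v\Big|\leq 2/n .
$$
\end{lemma}

\begin{proof}
The difference equals $n^2$ times the mean over $\cS$ of $Y=\sum_{v\in\cS}(X_v-\overline X_v)$, and $|Y|\leq1$. Divide the sites into boundedly many classes, so that the sets $V(v)$ are disjoint within each class. Given $\cS$ and $\omega_\cS$, the terms of one class are independent. By Hoeffding's inequality, the event
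$$
|Y|>n^{-3}\quad\text{and}\quad\max_v w_v\leq n^{-10}
$$
has probability at most $Ce^{-cn^4}$. By Fubini's theorem and Markov's inequality, outside a set of perturbations of measure $Cn^3e^{-cn^4}$, this event has probability at most $n^{-3}$ with respect to $\cS$. We conclude by a union bound over the families and the Borel--Cantelli lemma.
\end{proof}

We now prove Proposition~\ref{PropMain} in two steps, and deduce Theorem~\ref{Theo1} in three more.

The norm in the proposition is a Lipschitz function of $z$, with constant at most $2\Lambda^n/\delta_{j+1}$. So it suffices to bound it by $o(\eps_j)$ for $z=z_0$ in a fixed $e^{-n^2}$-net, which has at most $e^{Cn^2}$ points. Fix $z_0$, $t$ and two letters $a\neq b$. For $z,y\in N$, set
$$
A_k(z,y)=\Vert(\delta_y-\delta_{F_bz})P^{t-k-1}\Vert_{j+1},
$$
and
$$
\mathsf A=\frac1T\sum_{k<T}\bE\,A_k(z_k,F_az_k),\qquad
\overline{\mathsf A}=\frac1T\sum_{k<T}\bE\int A_k(z_k,y)\,\overline F_a(z_k,dy).
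$$
By the triangle inequality, it suffices to show that $\mathsf A$ and $\overline{\mathsf A}$ are $o(\eps_j)$, for every such pair of letters.

\step{First} We bound $\mathsf A$. Partition $N$ into at most $\exp(CL_{j+1}^2)$ sets of diameter at most $\delta_{j+1}^2$, and let $Y$ be the one containing $z_t$. By the chain rule for mutual information,
$$
\sum_{k<T}I(Y;a_{k+1}\mid a_1,\dots,a_k)\leq H(Y)\leq CL_{j+1}^2 .
$$
Up to $C\delta_{j+1}$, the quantity $A_k(z_k,F_az_k)$ is bounded by the total variation distance between the laws of $Y$ given $(a_1,\dots,a_k,a)$ and given $(a_1,\dots,a_k,b)$. By the inequalities of Pinsker and Cauchy--Schwarz,
$$
\mathsf A\leq C(L_{j+1}^2/T)^{1/2}+C\delta_{j+1}=o(\eps_j).
$$

\step{Second} We bound $\overline{\mathsf A}$. Define $B_k$ like $A_k$, with $P_\cS$ in place of $P$. Let $m_k(y)=1-\delta_yP_\cS^{t-k-1}(N)$ be the lost mass. We have
$$
|A_k(z,y)-B_k(z,y)|\leq m_k(y)+m_k(F_bz).
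$$
Testing against the constant function $1$ gives $m_k(y)\leq B_k(z,y)+m_k(F_bz)$. Therefore
\begin{equation}\label{AB}
A_k(z,y)\leq2B_k(z,y)+2m_k(F_bz).
\end{equation}
For $v\in\cS$, set
$$
X_v=\frac1T\sum_{K_1\leq k<T}\int_{\{v(z)=v\}}B_k(z,F_az)\;(\delta_{z_0}P_\cS^k)(dz),
$$
and let $w_v$ be the same expression with $B_k$ replaced by $1$. The function $B_k$ depends only on $\omega_\cS$, since $b\neq a$. By Proposition~\ref{PropSep}(i), we have $w_v\leq n^{-10}$. So Lemma~\ref{Lem2} applies to these families, indexed by $z_0$, $t$ and $b$. Observe that $\overline X_v$ is obtained from $X_v$ by integrating $B_k(z,\cdot)$ against $\overline F_a(z,\cdot)$.

Choose $k<T$ uniformly, run the walk up to time $k$, and condition on $v(x_k)\in\cS$. We claim that the following three quantities have mean $o(\eps_j)$: the indicator that the walk is killed before time $k$, the number $m_k(F_az_k)$, and the number $m_k(F_bz_k)$. Indeed, by $(*)$, sites other than $v(x_k)$ contribute at most $C/n$. If $v(x_k)$ blocks a step starting at a time other than $k$, then $k$ is repeated. Prescribing the letter $a_{k+1}$ multiplies the probability of this event by at most a constant. The claim follows from Proposition~\ref{PropSep}(ii).

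Using the claim, \eqref{AB} and $K_1/T=o(\eps_j)$, we obtain
$$
\sum_v\EE_vX_v\leq\mathsf A+o(\eps_j),\qquad
\overline{\mathsf A}\leq2\sum_v\EE_v\overline X_v+o(\eps_j).
$$
By Lemma~\ref{Lem2} and the first step, $\overline{\mathsf A}=o(\eps_j)$. This proves Proposition~\ref{PropMain}.

\step{Third} Set $r_i=\delta_i^2\Lambda^{-T_i}$. We claim that the following holds for all large $i$. If two probability measures $\sigma,\sigma'$ on $N$, or on $M$, are at Wasserstein distance at most $r_i$, then
\begin{equation}\label{ASF}
\Vert(\sigma-\sigma')P^t\Vert_{j}\leq7\eps_i\qquad\text{for all } j\geq i\text{ and } T_{j-1}\leq t\leq T_j .
\end{equation}

It suffices to treat $N$. Let $D_j$ be the maximum of the left side over these $t$. If $0\leq\psi\leq1$, then $\overline P\psi$ has Lipschitz constant at most $C/\eta\leq1/\delta_j$, by Lemma~\ref{Lem1}(iii). So Proposition~\ref{PropMain} gives
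$$
D_{j+1}\leq2\eps_j+\frac1{T_j}\sum_{k<T_j}\Vert(\sigma-\sigma')P^k\Vert_j
\leq2\eps_j+\frac{T_{j-1}}{T_j}+D_j\leq D_j+3\eps_j .
$$
Since $D_i\leq\Lambda^{T_i}r_i/\delta_i\leq\eps_i$ and $\eps_{j+1}=\eps_j^2$, the claim follows.

\step{Fourth} We prove (iii). This step and the next apply both to $M$ and to $N$. By \eqref{ASF}, the family $(P^t\vfi)_{t\geq0}$ is equicontinuous for every Lipschitz function $\vfi$, and hence for every continuous one. Moreover, by approximation, every continuous $\vfi$ with values in $[0,1]$ satisfies
\begin{equation}\label{unif}
\limsup_{t\to\infty}|P^t\vfi(z)-P^t\vfi(z')|\leq7\eps_i\qquad\text{if } d(z,z')\leq r_i .
\end{equation}

So $P$ is a contraction with relatively compact orbits on the space of continuous functions. By the theorem of Jacobs, de Leeuw and Glicksberg \cite[Chapter 16]{EFHN}, this space is the direct sum of two subspaces: the closed span of the eigenfunctions with eigenvalues of modulus $1$, and a subspace on which $P^t\to0$ strongly.

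Let $P\vfi=\zeta\vfi$ with $|\zeta|=1$, and let $z$ be a point with $|\vfi(z)|=\max|\vfi|=1$. Then $\vfi(z_t)=\zeta^t\vfi(z)$ along every trajectory from $z$. Fix a large $i$ with $7\eps_i<1$. By compactness, a given trajectory contains two points $z',z''$ with $d(z',z'')\leq r_i$ which are $k\geq 1$ steps apart, where $k$ is at most a constant $k_0$ independent of $\vfi$.

Suppose that $\zeta^k\neq1$. Choose a continuous $\psi:{\mathbb C}\to[0,1]$ with $\psi(\vfi(z'))=0$ and $\psi(\vfi(z''))=1$. Letting $t\to\infty$ with $\zeta^t\to1$, we contradict \eqref{unif} for $\psi\circ\vfi$. So $\zeta^q=1$ for $q=k_0!$.

Hence $P^{qt}$ converges strongly to a projection onto the fixed space of $P^q$. By \eqref{unif}, the unit ball of this space is equicontinuous. So its dimension is finite.

\step{Fifth} We prove (i) and (ii). The Ces\`aro means of $P$ converge strongly to a Markov projection $\Pi$ of finite rank, and every stationary measure satisfies $\nu\Pi=\nu$. Distinct ergodic stationary measures are mutually singular, so there are finitely many of them, say $\nu_1,\dots,\nu_s$. Write $\delta_x\Pi=\sum_iu_i(x)\nu_i$. The $u_i$ are continuous and non-negative, have sum $1$, and satisfy $Pu_i=u_i$ and $\nu_i(u_i)=1$.

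Thus $u_i=1$ on the support of $\nu_i$, and the supports are disjoint. They are invariant under the semigroup, and every non-empty closed invariant set carries a stationary measure. This gives (i).

The bounded martingale $u_i(x_k)$ converges with probability one to a limit $c_i$. By Breiman's theorem \cite{Br}, with probability one every limit point of the empirical measures is stationary. Testing against $u_i$ shows that any such limit point equals $\sum_ic_i\nu_i$. Testing against $u_i^2$ shows that $c_i^2=c_i$. Since $\bE c_i=u_i(x_0)$, this gives (ii). \qed

\section{Proof of Theorem~\ref{Theo2}}\label{Sec5}

The main point is that a singular stationary measure has no overlaps.

\begin{proposition}\label{PropSing}
Almost surely, for every singular stationary measure $\nu$ on $M$, the measures $F_1\nu,\dots,F_m\nu$ are mutually singular.
\end{proposition}

We use the heat kernel $W_\delta=e^{\delta^2\Delta}$ of $M$, for small $\delta$, and its following standard properties. It is a symmetric Markov kernel with mean displacement at most $C\delta$. It is at most $C\delta^{-d}$ everywhere, and at least $c\delta^{-d}$ at distance at most $\delta$. Finally,
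$$
{\rm Lip}(W_\delta\psi)\leq C\delta^{-1}\Vert\psi\Vert_\infty,\qquad
\Vert W_\delta u-u\Vert_1\leq C\delta\Vert\nabla u\Vert_{TV}.
$$

Let $\nu$ be stationary and let $g_j$ be the density $W_{\delta_j}\nu$. Fix $a\neq b$ and set $\Theta=F_b^{-1}F_a$. At level $L_j$, let $\overline\Theta(x,\cdot)$ be the image of $\overline F_a(x,\cdot)$ under $F_b^{-1}$. This kernel also has properties (iii) and (iv) of Lemma~\ref{Lem1}. For $A\geq1$, set
$$
G(u,u')=\min(u,\,u',\,uu'/A)\qquad(u,u'\geq0).
$$
This function is increasing, concave and $1$-Lipschitz in each variable separately. For an integrable function $g\geq0$, set
$$
\Phi(g)=\int G(g(x),g(\Theta x))\,dx,\qquad
\overline\Phi(g)=\iint G(g(x),g(y))\,\overline\Theta(x,dy)\,dx .
$$
The Jacobians are uniformly bounded, so both functionals are $C$-Lipschitz on $L^1$, with $C$ independent of $A$. We will show that $\Phi(g_j)$ is almost decreasing in $j$. The estimates below hold almost surely for all large $j$, simultaneously for all $\nu$ and all $A\in\{\delta_1^{-2d},\dots,\delta_j^{-2d}\}$.

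\step{First} We approximate $\nu$ by one of a small number of explicit measures. Let $i$ be the largest integer with $\exp(T_i^2)\leq L_j$. The inequality $\exp(T_{i+1}^2)>L_j$ gives $6\ell_i^4>2^j-1$. Hence
$$
\eps_j\leq\eps_i\leq C2^{-j/16}.
$$
Fix an $(r_i/2)$-net of $M$ with at most $e^{CT_i}$ points. Among the probability measures on this net with weights in $L_j^{-1}\ZZ$, there is one, say $\nu_0$, at Wasserstein distance at most $r_i$ from $\nu$. There are at most $e^n$ possibilities for $\nu_0$.

Let $\delta\in\{\delta_j,\delta_{j+1}\}$ and set
$$
\widetilde g=W_\delta\Big(\frac1T\sum_{T\leq t<2T}\nu_0P^t\Big).
$$
Since $\nu P^t=\nu$, inequality \eqref{ASF} gives $\Vert\widetilde g-W_\delta\nu\Vert_1\leq C2^{-j/16}$.

\step{Second} We claim that
\begin{equation}\label{conc}
|\Phi(g)-\overline\Phi(g)|\leq C2^{-j/16}\qquad\text{for } g=g_j\text{ and } g=g_{j+1}.
\end{equation}
It suffices to prove this for $\widetilde g$. Define $g_\cS\leq\widetilde g$ like $\widetilde g$, with $P_\cS$ in place of $P$. For $v\in\cS$, set
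$$
X_v=\int_{Q_v}G(g_\cS(x),g_\cS(\Theta x))\,dx,\qquad w_v=\int_{Q_v}g_\cS(x)\,dx .
$$
By Proposition~\ref{PropSep}(i), we have $w_v\leq n^{-11}+C\delta/\rho\leq n^{-10}$. So Lemma~\ref{Lem2} applies to these families, indexed by $\nu_0$, $\delta$, $A$ and $b$.

Whatever the values of the resampled variables, the image of $Q_v$ lies in the ball $B_v=B(\Theta v,C\rho)$. Hence both differences
$$
\Phi(\widetilde g)-\sum_v\EE_vX_v\qquad\text{and}\qquad\overline\Phi(\widetilde g)-\sum_v\EE_v\overline X_v
$$
lie between $0$ and a constant times
\begin{equation}\label{loss}
\sum_v\EE_v\int_{Q_v\cup B_v}(\widetilde g-g_\cS)\,dx .
\end{equation}

To bound \eqref{loss}, choose $t\in[T,2T)$ uniformly, run the walk from $\nu_0$, and choose $y$ with law $W_\delta(x_t,\cdot)$. The integral is the probability that $y\in Q_v\cup B_v$ and that the walk is killed before time $t$. The point $y$ lies in boundedly many of the sets $Q_v\cup B_v$. By $(*)$, killing by sites other than $v$ contributes at most $C/n$. The event $d(y,x_t)>\rho$ contributes at most $C\delta/\rho$.

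In the remaining case, there is $l<t$ with $a_{l+1}=a$ and $d(x_l,v)\leq C\rho$. If $y\in Q_v$, then $d(x_t,x_l)\leq C\rho$, so $t$ is repeated. If $y\in B_v$, then $d(F_bx_t,x_{l+1})\leq C\rho$, so $t+1$ is repeated with conditional probability at least $p_b$. By Proposition~\ref{PropSep}(ii), the sum \eqref{loss} is $o(\eps_j)$. This proves \eqref{conc}.

\step{Third} We claim that $\overline\Phi(g_{j+1})\leq\overline\Phi(g_j)+C\delta_j/\eta$.

We have $g_j=Wg_{j+1}$, where $W=W_{\delta'}$ for some $\delta'\leq\delta_j$. By property (iv), the measures $\overline\Theta(x,\cdot)$ and $\overline\Theta(x,\cdot)W$ differ by at most $C\delta_j/\eta$ in total variation. Set
$$
\Gamma(u,x)=\int G(u,g_j(y))\,\overline\Theta(x,dy).
$$
Since $0\leq G(u,\cdot)\leq u$, Jensen's inequality in the second variable of $G$ gives
$$
\overline\Phi(g_{j+1})\leq\int\Gamma(g_{j+1}(x),x)\,dx+C\delta_j/\eta .
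$$
The function $\Gamma$ is concave in $u$. By property (iii), it is Lipschitz in $x$ with constant $Cu/\eta$. Therefore
\begin{align*}
\int\Gamma(g_{j+1}(x),x)\,dx&\leq\iint\Gamma(g_{j+1}(x),x')\,W(x,x')\,dx\,dx'+C\delta_j/\eta\\
&\leq\int\Gamma(g_j(x'),x')\,dx'+C\delta_j/\eta .
\end{align*}
The last integral is $\overline\Phi(g_j)$, which proves the claim.

\step{Fourth} We prove Proposition~\ref{PropSing}. By the two preceding steps,
$$
\Phi(g_{j+1})\leq\Phi(g_j)+C2^{-j/16}.
$$
Take a large integer $k$ and set $A=\delta_k^{-2d}$. Then $\Phi(g_k)\leq\Vert g_k\Vert_\infty/A\leq C\delta_k^d$. Hence
\begin{equation}\label{upper}
\limsup_j\Phi(g_j)\leq C\delta_k^d+C2^{-k/16}.
\end{equation}

Let $\gamma=\min(\nu,\Theta^{-1}\nu)$. By the lower bound on the heat kernel,
$$
\int\min(g_j,g_j\circ\Theta)\,dx\geq\iint\min\big(W_{\delta_j}(x',x),W_{\delta_j}(\Theta x',\Theta x)\big)\,dx\,d\gamma(x')\geq c\,\gamma(M).
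$$
If $\nu$ is singular, then $\int\min(g_j,A)\,dx\to0$ as $j\to\infty$. Since $\min(u,u')\leq G(u,u')+\min(u,A)$, it follows that $\liminf_j\Phi(g_j)\geq c\,\gamma(M)$. Letting $k\to\infty$ in \eqref{upper}, we obtain $\gamma=0$. So $F_a\nu$ and $F_b\nu$ are mutually singular.

\step{Fifth} We claim that $h(\nu_i)\leq-\chi(\nu_i)$ for each $i$.

For any probability measure $\sigma$ on $M$, define $\chi(\sigma)$ by the same formula as before. Let $h(\sigma)$ be the mutual information between $a_1$ and $x_1$ when $x_0$ has law $\sigma$. This extends the definition of the Furstenberg entropy. The function $h$ is convex and weakly lower semicontinuous. If $\sigma$ has a bounded density $g$, set $S(\sigma)=-\int g\log g\,dx$. Then $S(\sigma)\leq0$, and a change of variables gives
$$
S(\sigma P)=S(\sigma)+\chi(\sigma)+h(\sigma).
$$

Let $\sigma$ be the normalized volume on a small ball on which $u_i\geq1-\eps$. The Ces\`aro means of $\sigma P^k$ converge to $\nu'=\sum_lc_l\nu_l$, with $c_i\geq1-\eps$. Summing the identity over $k$, we obtain $\chi(\nu')+h(\nu')\leq0$. The supports of the $\nu_l$ are disjoint and invariant under the semigroup, so $h(\nu')=\sum_lc_lh(\nu_l)$. The claim follows on letting $\eps\to0$.

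\step{Sixth} Let $\nu$ be an ergodic stationary measure. Its absolutely continuous and singular parts are both fixed by $P$, so one of them vanishes.

If $\nu$ is singular, then $x_1$ determines $a_1$, by Proposition~\ref{PropSing}. With the fifth step, this gives
$$
h(\nu)=H(p)\leq-\chi(\nu).
$$
If $\nu$ has a density $g$, then
$$
\log\frac{dF_{a_1}\nu}{d\nu}(x_1)=\log g(x_0)-\log g(x_1)-\log JF_{a_1}(x_0).
$$
So $\log g(x_0)-\log g(x_1)$ is integrable. Its mean is zero, since $x_0$ and $x_1$ have the same law. Hence
$$
h(\nu)=-\chi(\nu)\leq H(p).
$$
These two cases give Theorem~\ref{Theo2}. \qed

\section{Proof of Corollary~\ref{Cor}}\label{Section6}\label{Sec6}

The set of tuples with a common invariant probability measure is closed, by weak compactness. Since $\Diff^2(M)$ is dense in $\Diff^1(M)$, density of the complement will follow if we show that, almost surely, the maps $F_a=f_a\circ\phi_a$ have no common invariant probability measure.

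Suppose that $\nu$ is such a measure. Its singular part is invariant under every $F_a$, so it vanishes by Proposition~\ref{PropSing}. Thus $\nu$ has a density $g$, and $g(F_ax)JF_a(x)=g(x)$ for $\nu$-almost every $x$. For each $\theta\in\RRR/\ZZ$, the image of $\nu$ under the map
$$
x\mapsto(x,\ \theta-\log g(x))
$$
is then an invariant probability measure on $N$. These measures are mutually singular. This is impossible, since we showed in Section~\ref{Sec4} that the walk on $N$ has only finitely many ergodic stationary measures.

Finally, consider a tuple with no common invariant probability measure. There is no ${\mathbb F}_m$-invariant mean on $L^\infty(M)$, since its restriction to $C(M)$ would be an invariant measure. By a theorem of Guivarc'h, which is a special case of the main result of \cite{BG} (see Corollary~7 there), the absence of an invariant mean implies that $r_\spec(\lambda_M(\mu))<1$ for every adapted probability measure $\mu$. \qed

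\end{document}
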